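\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\g}{\mf{g}}
\newcommand{\h}{\mf{h}}
\newcommand{\p}{\mf{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mc{D}}
\newcommand{\cE}{\mc{E}}
\newcommand{\cF}{\mc{F}}
\newcommand{\cL}{\mc{L}}
\newcommand{\cM}{\mc{M}}
\newcommand{\cO}{\mc{O}}
\newcommand{\cW}{\mc{W}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\gr}{\on{gr}}
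\newcommand{\git}{/\!\!/}
\newcommand{\Ch}{\CC[\![\hbar]\!]}

\title{Simplicity of Quantized Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the quantized moduli space of flat $G$-connections on a closed surface of genus at least two, also known as the skein algebra of the surface, is a simple domain. This holds for every simply connected semisimple group $G$, both for a formal and for a transcendental quantization parameter. In particular, none of the singular strata of the moduli space survives quantization. The local part of the proof is a simplicity criterion for rings of differential operators on quotients $V\git H$. As an application, we obtain the Levasseur--Stafford conjecture for matrix invariants, and for all but finitely many representations (without trivial summands) of any given simple group.
\end{abstract}
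\maketitle

\section{Introduction}

\subsection{Closed Surfaces, and Moduli Spaces}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$, and let $G$ be a nontrivial simply connected semisimple group with Lie algebra $\g$. The moduli space of flat connections
$$\cM=\Hom(\pi,G)\git G$$
carries the Atiyah--Bott Poisson structure. It is singular, and it has proper Poisson subvarieties, formed by connections with extra automorphisms. For example, the trivial connection is a symplectic leaf by itself.

Li-Bland and \v{S}evera \cite{LBS1,LBS2} quantize the moduli spaces of coloured surfaces by fusing copies of the function algebra of $G$ along a skeleton. Each component of the surface must carry a domain wall, so closed surfaces are excluded. They also realize Poisson homogeneous spaces as Poisson subvarieties of spaces which they can quantize, and this raises the question of which Poisson subvarieties of a moduli space are inherited by its quantization. We answer this question for closed surfaces.

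To quantize $\cM$, one removes a disc from $\Sigma$, performs the fusion, and glues the disc back in by quantum Hamiltonian reduction \cite{AGS,BBJ2}. We recall this in \S~\ref{sec:Prelim}. The result is an algebra $A$ depending on a root $v$ of the usual parameter $q$. Its completion $\hat A$ in $\hbar=v-1$ is a deformation quantization of $\cM$. Over $\QQ(v)$ it is the skein algebra of $\Sigma$, spanned by ribbon graphs in $\Sigma\times[0,1]$; for $G=SL_2$ this is the Kauffman bracket skein algebra. Our main result (Theorems~\ref{thm:Formal} and \ref{thm:Generic}) is the following.
\begin{quote}
\emph{The algebra $\hat A[\hbar^{-1}]$ is simple. For every field $\Bbbk\supseteq\QQ(v)$, the skein algebra $A_\Bbbk$ is a simple domain with centre $\Bbbk$.}
\end{quote}
Thus the only Poisson subschemes of $\cM$ which deform along with it are $\emptyset$ and $\cM$. We use this result, and its proof, to show that
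\begin{itemize}
\item the skein algebra acts faithfully on every nonzero skein module of a 3-manifold with $\Sigma$ in its boundary,
\item representations of any given dimension exist for only finitely many values of $v$, and
\item the ring of differential operators on $V\git H$ is simple for most representations $V$ of a reductive group $H$, in the sense of Definition~\ref{def:Dom}.
\end{itemize}

For $G=SL_2$, Przytycki and Sikora \cite{PS} proved that the skein algebra is a domain and computed its centre, and L\^e \cite{Le} proved that it acts faithfully on the skein module of a handlebody when $q$ is not a root of unity. For general $G$, Baseilhac, Faitg and Roche \cite{BFR} proved that the skein algebras of surfaces \emph{with boundary} are domains. For the torus and $G=SL_2$, simplicity can be read off from the description by Frohman and Gelca \cite{FG}. As far as we know, simplicity was not known for any $G$ in any genus $g\geq2$.

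Levasseur and Stafford \cite{LS} asked whether the differential operators on $V\git H$ always form a simple ring; see also Schwarz \cite{Sch}. This conjecture is known for finite groups, for tori \cite{VdB1}, for the classical rings of invariants \cite{LS}, and for some representations of $SL_2$ \cite{VdB2}. Both problems are close to the conjecture of Losev, Mason-Brown and Matvieievskyi \cite{LMM} that canonical quantizations of conical symplectic singularities are simple.

Here is an outline of the proof. The first step (\S~\ref{sec:Diff}) concerns the Reynolds operator of a representation $V$ of $H$. Under an inequality between weights and roots, its integral kernel is square integrable. It therefore generates a semisimple $\cD$-module, and simplicity follows. The second step (\S\S~\ref{sec:Lin}--\ref{sec:Formal}) identifies $\hat A$, near a flat connection with automorphism group $H$, with a ring of differential operators on $V\git H$, where
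$$V=\h\oplus\g^{g-1}.$$
The required inequality holds because $g\geq2$. The last step (\S~\ref{sec:Generic}) excludes ideals over $\QQ(v)$ which escape to infinity as $v\to1$. We specialize such an ideal to a $p$-th root of unity, where its support must contain a symplectic leaf, and we return from there to $v=1$ through characteristic $p$.

We do not treat algebraic values of $v$ individually. We expect $A$ to remain simple whenever $v$ is not a root of unity.

\section{Preliminaries}\label{sec:Prelim}

\subsection{The Representation Variety}\label{sec:Rep}
Let $m:G^{2g}\to G$ be the product of $g$ commutators, so that $Z:=\Hom(\pi,G)=m^{-1}(1)$. The scheme $Z$ is connected \cite{Li}, and it is a complete intersection of codimension $\dim G$ with rational singularities \cite{HSS}. In particular, it is normal and irreducible.

Suppose that $x\in Z$ has a closed orbit. Its stabilizer $H$ is reductive. The complex $\g\to\g^{2g}\to\g$ computing $H^\bullet(\pi,\g)$ has $H^2\cong\h^*\cong\h$, so that
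\begin{equation}\label{eq:Tangent}
T_x^*Z\oplus\g/\h\cong\g^{2g}\quad\text{as $H$-modules.}
\end{equation}
We shall use two consequences of Luna's slice theorem \cite{Lun2}. First, the completed local ring of $\cM$ at $[x]$ consists of the invariants
\begin{equation}\label{eq:Luna}
\hat\cO_{\cM,[x]}=(\hat\cO_{Z,x})^{\g,H}.
\end{equation}
Second, the conjugacy class of $H$ defines a finite stratification of $\cM$, and the formal neighbourhood of $[x]$ in its stratum is the image of the $H$-fixed locus of the formal neighbourhood of $x$ in $Z$. We call the connected components of the strata \emph{leaves}. They are defined over $\bar\QQ$.

\subsection{Quantum Fusion}\label{sec:Fusion}
Let $S=\ZZ[v^{\pm1}]$ and $\hbar=v-1$, where $v$ is a root of $q$ over which the $R$-matrix and the ribbon element are defined. A ring used as a subscript denotes extension of scalars. Let $U$ be Lusztig's divided power quantum group over $S$ \cite{Lus}, let $\mc{C}$ be its braided category of integrable modules, and let $\nabla(\lambda)\in\mc{C}$ be the dual Weyl modules.

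Let $\mathbf{O}$ be the quantized function algebra of $G$ over $S$ \cite{LusZ}. After twisting its product by one $R$-matrix, it becomes an algebra $\cF$ in $\mc{C}\boxtimes\mc{C}$. One thinks of $\cF$ as attached to an edge, with one copy of $\mc{C}$ for each half edge. The \emph{fusion} functor $\mc{C}^{\boxtimes n}\to\mc{C}$ is the tensor product, made monoidal by the shuffle braid. In this braid the $i$-th strand of the second factor crosses the $j$-th strand of the first factor when $i<j$, and all the crossings have the same sign.

Fusing the two half edges of $\cF$ gives the reflection equation algebra $\cE$. We write $\epsilon$ for its counit and $\cE^+=\ker\epsilon$. The complement of a disc in $\Sigma$ has a skeleton with one vertex and $2g$ edges. Fusing the $4g$ half edges of $\cF^{\boxtimes 2g}$, in their order at the vertex, gives an algebra $\cL$ in $\mc{C}$ \cite{AGS,BBJ1}.\footnote{In \cite{LBS1,LBS2} the fusion is performed in the Drinfel'd category. See \cite{KKMP} for the comparison, and \cite{KKMP,Pul} for the independence of the skeleton.} The holonomy around the boundary is a morphism of algebras $\mu:\cE\to\cL$ in $\mc{C}$. We need the following known facts.

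\begin{itemize}
\item[(F1)] \emph{The classical limit} \cite{BBJ1,GaJS}. At $v=1$, the morphism $\mu$ becomes $m^*:\ZZ[G]\to\ZZ[G^{2g}]$. The bracket $\{\cdot,\cdot\}$ induced by $\hbar^{-1}[\cdot,\cdot]$ is a multiple of the Fock--Rosly bracket, and it is nondegenerate at every point of $Z$.

\item[(F2)] \emph{The moment map equation} \cite{BBJ2,GaJS}. For $E\in\mc{C}$ there is a natural map $\cE\otimes E\to E\otimes\cE$, $h\otimes a\mapsto\sum a'\otimes h'$, composed of $R$-matrices. It is the flip when $v=1$ or when $E$ is trivial. For $E=\cL$ we have $\mu(h)a=\sum a'\mu(h')$. The formula $h\triangleright a=\sum\epsilon(h')a'$ defines an action of $\cE$ on $E$. For $h\in\cE^+$, the operator $\hbar^{-1}h\,\triangleright$ reduces at $v=1$ to the action of an element $\xi_h\in\g$, and $d_1h\mapsto\xi_h$ is an isomorphism $T_1^*G\to\g$.

\item[(F3)] \emph{Roots of unity} \cite{Lus,LusR,GaJS}. Let $p$ be a large prime, and specialize $v$ to a primitive $p$-th root of unity $\zeta$. The quantum Frobenius map $\Fr:\ZZ[\zeta][G]\to\mathbf{O}_{\ZZ[\zeta]}$ has central image, and modulo $\zeta-1$ it is the usual Frobenius map of $\mathbb{F}_p[G]$. Its tensor power embeds $\ZZ[\zeta][G^{2g}]$ in the centre of $\cL_{\ZZ[\zeta]}$, and this subalgebra acts on $\cL_{\ZZ[\zeta]}=\mathbf{O}_{\ZZ[\zeta]}^{\otimes2g}$ factor by factor. The action of $U$ on the subalgebra is through the conjugation action of $G$, and $\mu\circ\Fr=\Fr\circ\, m^*$. Finally, let $\Phi_p$ be the cyclotomic polynomial. If $\tilde f$ is a lift of $\Fr f$, then $\Phi_p(v)^{-1}[\tilde f,\cdot\,]$ induces on the subalgebra a nonzero scalar multiple of $\{f,\cdot\}$.

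\item[(F4)] \emph{Invariants} \cite{Lus,Par}. The $U$-module $\cL$ has a filtration by dual Weyl modules, so that taking invariants of $\cL$ commutes with specialization of $v$.
\end{itemize}
By (F2), $\mu(\cE)$ commutes with $\cL^U$, and for every $U$-submodule $E\subseteq\cL$,
\begin{equation}\label{eq:Moment}
[\mu(h),a]\in h\triangleright a+\hbar\, E\,\mu(\cE^+),\qquad h\in\cE^+,\quad a\in E.
\end{equation}

\subsection{Reduction}
Let $R=\QQ[v]_{(\hbar)}$ and $K=\QQ(v)$. We define
$$P:=\cL_R/\cL_R\,\mu(\cE^+),\qquad A:=P^U,$$
and we let $\hat A$ be the $\hbar$-adic completion of $A\otimes_\QQ\CC$. The Peter--Weyl decomposition holds over $R$, so integrable modules have a natural projection onto their invariants. In particular, $A$ is a quotient algebra of $\cL_R^U$. By \cite{BBJ2,Coo,GuJS}, $A_K$ is the skein algebra of $\Sigma$.

\begin{Lemma}\label{lem:Flat}
The modules $P$ and $A$ have no $\hbar$-torsion. Moreover $P/\hbar P=\QQ[Z]$ and $A/\hbar A=\QQ[\cM]$.
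\end{Lemma}
\begin{proof}
Take a free resolution of the $\cE_R$-module $R$; it remains a resolution modulo $\hbar$. Tensoring it with $\cL_R$ gives a complex of torsion free $R$-modules with $H_0=P$. The $\hbar$-torsion of $H_0$ vanishes if $H_1$ of the reduced complex does. This $H_1$ is $\on{Tor}_1^{\QQ[G]}(\QQ[G^{2g}],\QQ)$, which is zero since $Z$ is a complete intersection of codimension $\dim G$. The remaining claims follow from (F1) and the exactness of invariants.
\end{proof}

\subsection{Completions}\label{sec:Compl}
By a \emph{quantization} we mean an $\hbar$-adically complete, torsion free $\Ch$-algebra $B$ such that $B/\hbar B$ is commutative and noetherian. Such an algebra is noetherian, and its left ideals are closed. If $\mf{a}\subset B$ is an ideal containing $\hbar$, then the $\mf{a}$-adic completion of $B$ is a quantization of the $\mf{a}$-adic completion of $B/\hbar B$ (cf. \cite{Los2}).\footnote{The filtration $F^n=\sum_i\hbar^i\mf{a}^{n-2i}$ defines the $\mf{a}$-adic topology. Its Rees ring $\bigoplus F^nt^n$ is noetherian, since modulo the central elements $\hbar,\hbar t,\hbar t^2$ it is commutative and finitely generated over $B/\hbar B$. Hence the Artin--Rees lemma holds.}

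For a symplectic vector space $T$, let $\cW(T)$ be the completed Weyl algebra, with relations $[a,b]=\hbar\,\omega(a,b)$ for $a,b\in T$. It is the product of its homogeneous components, where $T$ has degree $1$ and $\hbar$ has degree $2$. If a reductive group $H$ acts on $T$, then symmetrized quadratic elements define a Lie algebra morphism $\phi_T:\h\to\hbar^{-1}\cW(T)$ which generates the action. Every $H$-equivariant quantization of a symplectic formal disc with cotangent space $T$ is equivariantly isomorphic to $\cW(T)$. Indeed, this is the quantum Darboux theorem, together with the fact that the automorphism group of $\cW(T)$ is an extension of $Sp(T)$ by a pro-unipotent group.

\section{Differential operators on quotients}\label{sec:Diff}
In this section $H$ is a complex reductive group, possibly disconnected, and $V$ is a finite dimensional representation of $H$. For a cocharacter $\lambda:\CC^\times\to H$, let $\rho_V(\lambda)$ denote the sum of the positive weights of $\lambda$ on $V$, counted with multiplicity.

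\begin{Definition}\label{def:Dom}
We say that $V$ \emph{dominates} $\h$ if $\rho_V(\lambda)>\rho_\h(\lambda)$ for every nontrivial cocharacter $\lambda$.
\end{Definition}

Let $\cD=\cD(V)$ be the ring of polynomial differential operators on $V$, and let $\bar\cD$ be the image of the restriction map $\cD^H\to\cD(V\git H)$.

\begin{Theorem}\label{thm:Diff}
Suppose that $V$ dominates $\h$. Then both $\bar\cD$ and $\cD(V\git H)$ are simple rings.
\end{Theorem}

The proof rests on the following Lemma. Let $e\in\on{End}_\CC\CC[V]$ be the Reynolds operator, that is, the equivariant projection onto $\CC[V]^H$.

\begin{Lemma}\label{lem:Reynolds}
If $V$ dominates $\h$, then the $\cD$-bimodule $\cD e\cD\subseteq\on{End}_\CC\CC[V]$ is semisimple.
\end{Lemma}
\begin{proof}
Let $X=H\times V$, and consider the morphism
$$a:X\to V\times V,\qquad (h,y)\mapsto(y,hy).$$
Choose a smooth variety $\bar X$ containing $X$ as a dense open subset, such that $a$ extends to a projective morphism $\bar a:\bar X\to V\times V$. Let $\Omega=dh\wedge dy$ be the product of a left invariant algebraic volume form on $H$ and a constant one on $V$.

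We claim that $\Omega$ is regular on $\bar X$. Fix a maximal compact subgroup $H_c\subset H$ and an $H_c$-invariant hermitian norm on $V$. Performing the Gaussian integral over $V$ gives
$$\int_X \exp\big({-|y|^2-|hy|^2}\big)\,|\Omega|^2=\text{const}\cdot\int_H\frac{|dh|^2}{\det(1+h^*h)}.$$
Write $H=H_c\exp(\mf{a})H_c$, where $\mf{a}$ is the real span of the cocharacters of a maximal torus. At $\lambda\in\mf{a}$, the density of the Haar measure is bounded by a multiple of $\exp(2\rho_\h(\lambda))$, while the determinant is at least $\exp(2\rho_V(\lambda))$. The function $\rho_V-\rho_\h$ is linear on the cones of a rational fan, so by hypothesis it is bounded below by a positive multiple of $|\lambda|$. Hence the integral converges. The Gaussian extends to a continuous positive function on $\bar X$, so $\Omega$ is locally square integrable on $\bar X$. It therefore has no poles.

We now use direct images of right $\cD$-modules on the affine variety $V\times V$. By the decomposition theorem \cite{BBD} and the Riemann--Hilbert correspondence, $\bar B:=\mc{H}^0\bar a_+\omega_{\bar X}$ is a semisimple $\cD\otimes\cD$-module. The regular form $\Omega$ defines an element $\Omega\otimes1\in\bar B$. Restriction to $X$ is a morphism
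$$\bar B\to B:=\mc{H}^0a_+\omega_X=\omega(X)\otimes_{\cD(X)}a^*(\cD\otimes\cD).$$
Tensor $B$ with $\CC[V]$ over the second copy of $\cD$. Since the first component of $a$ is the projection $\on{pr}:X\to V$, we get
$$B\otimes_{\cD}\CC[V]=\omega(X)\otimes_{\cD(X)}\on{pr}^*\cD=H^{\mathrm{top}}_{\mathrm{dR}}(H)\otimes\omega(V).$$
The invariant integral $\CC[H]\to\CC$ kills derivatives along invariant vector fields, so it defines a functional on $H^{\mathrm{top}}_{\mathrm{dR}}(H)$. We obtain a morphism of right $\cD\otimes\cD$-modules
$$\bar B\to B\to\Hom_\CC(\CC[V],\omega(V)).$$
It sends $\Omega\otimes1$ to the operator which takes $\varphi$ to the average over $h$ of $\varphi(hy)\,dy$, that is, to $e(\varphi)\,dy$. After trivializing $\omega(V)$ by $dy$, the target is the bimodule $\on{End}_\CC\CC[V]$. Thus $\cD e\cD$ is a subquotient of $\bar B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Diff}]
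Both rings contain $\CC[V]^H$. By taking repeated commutators with functions, we see that a nonzero ideal in either ring contains a nonzero $f\in\CC[V]^H$.

For any $b\in\cD$ we have $f^nb\in\cD f$ for large $n$. Hence every element of $\cD e\cD/\cD fe\cD$ is killed on the left by a power of $f$. By Lemma~\ref{lem:Reynolds} this quotient embeds in $\on{End}_\CC\CC[V]$, where left multiplication by $f$ is injective. The quotient is therefore zero, and
$$e=\sum_i a_i\,f\,e\,b_i\quad\text{for some }a_i,b_i\in\cD.$$
Multiply by $e$ on both sides. Since $ebe=\bar be$, where $\bar b\in\cD^H$ is the average of $b$, we find that $1=\sum_i\bar a_if\bar b_i$ in $\bar\cD$.
\end{proof}

\begin{remark}
The relation between square integrability and minimal extensions of $\cD$-modules goes back to Barlet and Kashiwara \cite{BK}. Inequalities like that of Definition~\ref{def:Dom} occur in the temperedness criterion of Benoist and Kobayashi \cite{BeKo}, and in gauge theory, where they govern the convergence of averages of Gaussians over $H$ \cite{GW,Gai}.
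\end{remark}

\begin{remark}
The statement about $\bar\cD$ fails if equality is allowed. For $H=SL_2$ and $V=\CC^2\oplus\CC^2$ we have $\rho_V=\rho_\h$ and $\CC[V]^H=\CC[y]$. The ring $\bar\cD$ is generated by $y$, $y\partial$ and $(y\partial+2)\partial$, and it acts on the line $y^{-1}\CC[y]/\CC[y]$.
\end{remark}

\section{Closed surfaces}

\subsection{Linearizing the Moment Map}\label{sec:Lin}
Until the end of \S~\ref{sec:Formal} we work over $\Ch$. Let $\hat\cE$ be the completion of $\cE$ at $\mf{m}=\cE^++\hbar\cE$. Let $\hat\cL$ be the completion of $\cL$ at the ideal $\mf{z}$ generated by $\mu(\mf{m})$, so that $\hat\cL/\mf{z}=\CC[Z]$.

\begin{Lemma}\label{lem:Lin}
There is a morphism of Lie algebras $\phi:\g\to\hbar^{-1}\hat\cL$ such that
\begin{itemize}
\item $\hbar\phi(\g)$ and $\mu(\cE^+)$ generate the same left ideal of $\hat\cL$, and
\item the derivations $[\phi(\xi),\cdot\,]$ integrate to a rational action of $G$ on each $\hat\cL/\mf{z}^n$, which for $n=1$ is the conjugation action.
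\end{itemize}
\end{Lemma}
\begin{proof}
Commutators in $\hat\cE$ lie in $\hbar\hat\cE^+$. Hence $[\mf{m}^i,\mf{m}^j]\subseteq\hbar\,\mf{m}^{i+j-1}$, and the spaces $\mf{n}_i=\hbar^{-1}(\hat\cE^+\cap\mf{m}^{i+1})$ satisfy $[\mf{n}_i,\mf{n}_j]\subseteq\mf{n}_{i+j}$. They are ideals of finite codimension in the complex Lie algebra $\mf{n}_0=\hbar^{-1}\hat\cE^+$. Since $\triangleright$ is an action, the isomorphism $\mf{n}_0/\mf{n}_1\to\g$, $\hbar^{-1}h\mapsto\xi_h$, preserves brackets. By Whitehead's lemma its inverse lifts step by step to a Lie algebra morphism $\iota:\g\to\mf{n}_0$. We set $\phi=\mu\circ\iota$.

By Nakayama's lemma $\hbar\iota(\g)$ generates the left ideal $\hat\cE^+$, which gives the first claim. The derivations $[\phi(\xi),\cdot\,]$ preserve $\mu(\mf{m})$, and so they preserve $\mf{z}^n$. By \eqref{eq:Moment} they also preserve the image of $E\mu(\hat\cE)$ in $\hat\cL/\mf{z}^n$, for any $U$-submodule $E\subset\cL$ of finite rank. These images are finite dimensional and exhaust $\hat\cL/\mf{z}^n$. As $G$ is simply connected, the action integrates. By \eqref{eq:Moment} it is the conjugation action modulo $\mf{z}$.
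\end{proof}

\subsection{The Local Model}\label{sec:Local}
Fix a point $x\in Z$ with closed orbit, let $H$ be its stabilizer, and choose an $H$-stable decomposition $\g=\h\oplus\p$. Let $\hat\cL_x$ be the completion of $\hat\cL$ at $x$, and let $T_x$ be the cotangent space of $G^{2g}$ at $x$, which is symplectic by (F1). Lemma~\ref{lem:Lin} provides an action of $H$ on both, and we fix an equivariant isomorphism $\hat\cL_x\cong\cW(T_x)$.

The linear part of $\hbar\phi$ is an $H$-equivariant map $\g\to T_x$. Its kernel is $\h$ by nondegeneracy, its image is isotropic since $\hbar\phi$ vanishes at $x$, and its cokernel is $T_x^*Z$. Using \eqref{eq:Tangent}, we get
\begin{equation}\label{eq:Tx}
\g^{2g}\cong T_x=(\p\oplus\p^*)\oplus W,
\end{equation}
where $\p$ is identified with the image of $\g$, and $W$ is the symplectic complement of $\p\oplus\p^*$. A symplectic representation of a reductive group is determined by the underlying module, so
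$$W\cong V\oplus V^*,\qquad V:=\h\oplus\g^{g-1}.$$

\begin{Theorem}\label{thm:Local}
The completion of $\hat A$ at $[x]$ is isomorphic to
$$\big(\cW(W)/\cW(W)\hbar\phi_W(\h)\big)^H.$$
\end{Theorem}

This is a quantum slice theorem in the spirit of Losev \cite{Los1}. In general such a theorem allows $\phi_W$ to be shifted by a character of $\h$, and simplicity depends on the shift. We first show that no shift occurs.

\begin{Lemma}\label{lem:NoShift}
The restriction of $\phi$ to $\h$ is $\phi_{T_x}$.
\end{Lemma}
\begin{proof}
Both morphisms generate the action of $\h$, so their difference is a character $\theta_x:\h\to\hbar^{-1}\Ch$. At the trivial connection $1\in Z$ we have $\theta_1=0$, since $\g$ is semisimple. It suffices to show that $\theta_x(\lambda)=0$ for each cocharacter $\lambda$ of $H$. We do this by comparing $x$ with $1$ along the fixed locus $Z^\lambda$.

This locus is connected. Indeed, it is $\Hom(\pi,M)$, where $M$ is the centralizer of $\lambda$ in $G$. The Levi subgroup $M$ is the product of its central torus $M_0$ and its simply connected derived group $M'$. So $\Hom(\pi,M)$ is the image of $M_0^{2g}\times\Hom(\pi,M')$, which is connected by \cite{Li}.

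Consider the $\Ch$-module
$$C=\hat\cL/(\hat\cL\,\hat\cL_{>0}+\hat\cL_{<0}\,\hat\cL),$$
where the subscripts denote the spans of the vectors of positive and negative weight for $\lambda$. Then $C/\hbar C$ is the quotient of the ring $\hat\cL/\hbar\hat\cL$ by the ideal generated by the vectors of nonzero weight. It is noetherian and $\mf{z}$-adically complete, so its maximal ideals are the points $y\in Z^\lambda$. Linearizing the action of $\lambda$ at $y$, we see that its completion at $y$ is the power series ring on $T_y^\lambda$. Thus $C/\hbar C$ is regular with connected spectrum. It is therefore a domain, and it embeds in its completion at $1$.

For $y\in\{1,x\}$, define $C_y$ in the same way, starting from $\hat\cL_y\cong\cW(T_y)$. Normal ordering shows that $C_y\cong\cW(T_y^\lambda)$, and that the image of $\hbar\phi_{T_y}(\lambda)$ in $C_y$ is the scalar $-\tfrac12\hbar\rho_{T_y}(\lambda)$. By \eqref{eq:Tx} this scalar is $-\hbar g\rho_\g(\lambda)$ at both points. Hence the element
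$$u=\hbar\phi(\lambda)+\hbar g\rho_\g(\lambda)\in C$$
maps to $\hbar\theta_y(\lambda)\in C_y$. In particular it maps to zero in $C_1$. The map $C\to C_1$ is injective modulo $\hbar$ and $C_1$ is torsion free, so $u\in\hbar^nC$ for all $n$, by induction. Therefore $u$ maps to zero in $C_x$.
\end{proof}

For $\xi\in\p\subset T_x$ we write $\partial_\xi=\hbar^{-1}\xi$. We regard $\p^*\subset T_x$ as the coordinates on $\p$, so that $\cW(\p\oplus\p^*)$ is a completed ring of differential operators with coefficients in $\hat\cO_{\p,0}$. The component of $\phi(\xi)$ of lowest degree is $\partial_\xi$, which has degree $-1$.

\begin{Lemma}\label{lem:Unique}
Suppose that $\phi':\g\to\hbar^{-1}\cW(T_x)$ is an $H$-equivariant Lie algebra morphism which agrees with $\phi$ on $\h$ and in negative degrees. Then an $H$-equivariant automorphism of $\cW(T_x)$ takes $\phi$ to $\phi'$.
\end{Lemma}
\begin{proof}
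Let $c$ be the lowest nonzero component of $\phi-\phi'$, of degree $k\geq0$. Since both maps preserve brackets, comparing the terms of degree $k-1$ gives
$$[\partial_\xi,c(\eta)]=[\partial_\eta,c(\xi)],\qquad\xi,\eta\in\p.$$
By the Poincar\'e lemma, $c(\xi)=[\partial_\xi,b]$ for some $b\in\hbar^{-1}\cW(T_x)$ of degree $k+1$. By averaging, we may take $b$ to be $H$-invariant. The automorphism $\exp(\on{ad}b)$ fixes $\phi|_\h$, and it takes $\phi$ to a morphism which agrees with $\phi'$ in degrees up to $k$. The product of these automorphisms over all $k$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Local}]
In exponential coordinates, the $\g$-module coinduced from an $\h$-module $F$ is $\hat\cO_{\p,0}\,\hat\otimes\,F$. The action is given by an $H$-equivariant Lie algebra morphism
$$\g\to\on{Der}\hat\cO_{\p,0}\ltimes(\hat\cO_{\p,0}\otimes\h).$$
At the origin it sends $\xi\in\p$ to $\partial_\xi$, and it sends $\xi\in\h$ to the sum of a linear vector field and $1\otimes\xi$. Composing with $\phi_W$, we get a morphism $\phi':\g\to\hbar^{-1}\cW(T_x)$. Since $\p$ is self-dual, $\h$ acts on it with trace zero, so $\phi'|_\h=\phi_{T_x}$. By Lemmas~\ref{lem:NoShift} and \ref{lem:Unique}, we may assume that $\phi=\phi'$.

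By Nakayama's lemma, $\phi'(\g)$ spans the same left $\hat\cO_{\p,0}$-module as the $\partial_\xi$ together with $\phi_W(\h)$. Therefore
\begin{equation}\label{eq:Px}
P_x:=\hat\cL_x/\hat\cL_x\,\mu(\cE^+)\cong\hat\cO_{\p,0}\,\hat\otimes\,\big(\cW(W)/\cW(W)\hbar\phi_W(\h)\big).
\end{equation}
The proof of Lemma~\ref{lem:Flat} shows that $P_x$ is torsion free, and $P_x/\hbar P_x=\hat\cO_{Z,x}$. Let $A_x\subset P_x$ be the algebra of $H$-invariant elements killed by $\mu(\cE^+)$. In terms of \eqref{eq:Px}, these are the $H$-invariant elements which are constant along $\p$. So $A_x$ is the algebra in the statement.

Elements of $\cL^U$ commute with $\phi(\g)$, so they are $G$-invariant. This gives an algebra morphism from the completion of $\hat A$ at $[x]$ to $A_x$. Modulo $\hbar$ we have
$$\hat\cO_{\cM,[x]}\to A_x/\hbar A_x\to(\hat\cO_{Z,x})^{\g,H}.$$
The second map is injective because $P_x$ is torsion free, and the composite is bijective by \eqref{eq:Luna}. Thus our morphism is bijective modulo $\hbar$. Both sides are $\hbar$-adically complete and torsion free, so it is an isomorphism.
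\end{proof}

\subsection{A Formal Parameter}\label{sec:Formal}
The Killing form of $\g$ makes $V$ an orthogonal representation of $H$. Let $V_1$ be the orthogonal complement of $V^H$, and let $W_1=V_1\oplus V_1^*$. By Theorem~\ref{thm:Local},
\begin{equation}\label{eq:Split}
A_x\cong\cW(W^H)\,\hat\otimes\,\big(\cW(W_1)/\cW(W_1)\hbar\phi_{W_1}(\h)\big)^H.
\end{equation}
By \S~\ref{sec:Rep} and \eqref{eq:Px}, the leaf through $[x]$ is cut out in $\hat\cO_{\cM,[x]}$ by the invariants of positive degree in the second factor.

\begin{Lemma}\label{lem:Leaves}
The zero set of a Poisson ideal of $\CC[\cM]$ is a union of leaves.
\end{Lemma}
\begin{proof}
Suppose that the ideal vanishes at $[x]$. Its completion is stable under the derivations $\{w,\cdot\}$, $w\in W^H$, which are the partial derivatives along the leaf. So it vanishes on the formal neighbourhood of $[x]$ in the leaf. The zero set thus meets each leaf in an open and closed subset.
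\end{proof}

\begin{Lemma}\label{lem:Slice}
The algebra $A_1:=\big(\cD(V_1)/\cD(V_1)\h\big)^H$ is simple.
\end{Lemma}
\begin{proof}
We have $\rho_{V_1}=\rho_\h+(g-1)\rho_\g$, and $\rho_\g$ is positive on nontrivial cocharacters since $G$ is semisimple. So $V_1$ dominates $\h$. By Theorem~\ref{thm:Diff}, it remains to show that an operator $b\in\cD(V_1)$ which kills $\CC[V_1]^H$ lies in $\cD(V_1)\h$.

Let $N\subseteq T^*V_1$ be the scheme-theoretic zero fibre of the moment map. The graded ring $\CC[N]$ embeds in its completion, and hence, by \eqref{eq:Px}, in $\hat\cO_{Z,x}$. Since $Z$ is normal, $\CC[N]$ is a domain.

Suppose that $b$ has order $k$ and symbol $\sigma$. Applying $b$ to $(f-f(y))^k$ shows that $\sigma(y,d_yf)=0$ for all $y\in V_1$ and $f\in\CC[V_1]^H$. Generic orbits in an orthogonal representation are closed \cite{Lun1}, so for generic $y$ the covectors $d_yf$ fill the fibre of $N$ over $y$. Hence $\sigma$ vanishes on a nonempty open subset of $N$, and so it is zero in $\CC[N]$. We may therefore lower the order of $b$ by subtracting an element of $\cD(V_1)\h$, and we conclude by induction.
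\end{proof}

\begin{Theorem}\label{thm:Formal}
The only quotient algebras of $\hat A$ without $\hbar$-torsion are $0$ and $\hat A$. Equivalently, $\hat A[\hbar^{-1}]$ is simple.
\end{Theorem}
\begin{proof}
Let $Q=\hat A/I$ be nonzero and torsion free. Then $Q$ is a quantization of a nonempty Poisson subscheme $Y\subseteq\cM$. By Lemma~\ref{lem:Leaves} and the finiteness of the set of leaves, there is a point $[x]\in Y$ near which $Y$ coincides, as a set, with the leaf through $[x]$. Let $Q_x$ be the completion of $Q$ at $[x]$. By \S~\ref{sec:Compl}, it is a nonzero torsion free quotient of \eqref{eq:Split}.

The ideal of the leaf is nilpotent in $Q_x/\hbar Q_x$. Hence $Q_x/\hbar Q_x$ is a finite module over the power series ring on $W^H$. The derivations $\{w,\cdot\}$, $w\in W^H$, define a connection on this module, so their common kernel is finite dimensional.

Let $B\subseteq Q_x$ be the centralizer of $W^H$. Since $Q_x$ is torsion free, $B/\hbar B$ embeds in the kernel just described. Thus $B[\hbar^{-1}]$ is a nonzero finite dimensional algebra over $\CC(\!(\hbar)\!)$.

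The second factor of \eqref{eq:Split} maps to $B$. Moreover $\h$ acts on $V_1$ with trace zero, so the embedding $\cD(V_1)\subset\cW(W_1)[\hbar^{-1}]$ takes the vector fields of $\h$ to $\phi_{W_1}(\h)$. We obtain a morphism of $\CC$-algebras
$$A_1\to B[\hbar^{-1}],$$
which is injective by Lemma~\ref{lem:Slice}. Suppose that $V_1\neq0$. Its quadratic form $f\in A_1$ is not nilpotent, and $[\mathrm{eu},f]=2f$ for the Euler operator $\mathrm{eu}\in A_1$. In a finite dimensional algebra this relation forces $f$ to be nilpotent, which is a contradiction.

So $V_1=0$, and the leaf through $[x]$ is open in $\cM$. As $\cM$ is reduced and irreducible, $Y=\cM$ and $I\subseteq\hbar\hat A$. Since $Q$ is torsion free, $I=\hbar I$, and so $I=0$.
\end{proof}

\subsection{A Transcendental Parameter}\label{sec:Generic}

\begin{Theorem}\label{thm:Generic}
For every field $\Bbbk\supseteq K=\QQ(v)$, the algebra $A_\Bbbk$ is a simple domain with centre $\Bbbk$.
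\end{Theorem}

This does not follow directly from Theorem~\ref{thm:Formal}, because completion destroys a subquotient on which $\hbar$ is invertible, such as $R[y]/(1-\hbar y)$. We exclude such subquotients in Lemma~\ref{lem:Visible}, after two finiteness statements.

\begin{Lemma}\label{lem:GenFree}
Let $N$ be a subquotient of the left regular module of $\cL_{\QQ[v^{\pm1}]}$. If $N_K\neq0$, then $N/\Phi_p(v)N\neq0$ for all large primes $p$.
\end{Lemma}
\begin{proof}
We work over $\QQ[v^{\pm1}]$, and we construct a filtration of $\cL$ with noetherian associated graded ring (cf. \cite{BFR}). Write $|\nu|=\langle\nu,2\rho^\vee\rangle$ for a weight $\nu$, where $2\rho^\vee$ is the sum of the positive coroots. The Peter--Weyl filtration \cite[Chapter~29]{Lus} has
$$\gr\cF=\bigoplus_\lambda\nabla(-w_0\lambda)\otimes\nabla(\lambda),$$
with the summand $\lambda$ in degree $|\lambda|$. Up to units, its product is the Cartan product in each factor, so it is generated by the summands with $\lambda$ fundamental. The Cartan product commutes with the braiding up to a power of $v$, and the $R$-matrix is triangular. Hence a weight vector in a fundamental summand commutes with every homogeneous weight vector up to a power of $v$, modulo the ideal generated by the vectors of higher weight in the same summand.

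Now $\cL=\cF^{\otimes2g}$ is graded, as a module, by the weights $\nu_1,\dots,\nu_{4g}$ of the half edges. Each crossing in the shuffle braid contributes a power of $v$, plus terms which change $(\nu_i,\nu_j)$ by $\pm(\beta,-\beta)$. Here $i<j$, $\beta$ is a nonzero sum of positive roots, and the sign is the same for all crossings. With this sign, filter $\cL$ by the nonnegative degree
$$(8g+1)\sum_{k=1}^{2g}|\lambda_k|\pm\sum_{j=1}^{4g}j\,|\nu_j|.$$
Then $\gr\cL$ is a twist of $(\gr\cF)^{\otimes2g}$ by a bicharacter. Its augmentation ideal is therefore generated by a finite sequence of homogeneous elements of positive degree, each normal modulo the preceding ones. A nonnegatively graded ring is noetherian if its quotient by a normal homogeneous element of positive degree is \cite[Lemma~8.2]{ATV}. So $\gr\cL$ is noetherian.

It follows that the $\QQ[v^{\pm1}]$-torsion submodule of $\gr N$ is finitely generated over $\gr\cL$, and so it is killed by a single $c\neq0$. After inverting $c$, the graded pieces of $\gr N$ are finitely generated and torsion free, hence free. Thus $N[c^{-1}]$ is a nonzero free module, and it suffices to take $\Phi_p\nmid c$.
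\end{proof}

\begin{Lemma}\label{lem:Finite}
Let $p$ and $\zeta$ be as in (F3), and let $\Lambda=\ZZ_{(p)}[\zeta]$. Then $\cL_\Lambda$ is a finite module over its central subalgebra $\Lambda[G^{2g}]$.
\end{Lemma}
\begin{proof}
By (F3) it suffices to show that $\mathbf{O}_\Lambda$ is finite over $\Fr\Lambda[G]$. We have $\mathbf{O}=\mathbf{O}^-\mathbf{O}^+$, where $\mathbf{O}^\pm\cong\bigoplus_\lambda\nabla(\lambda)$ are the subalgebras of matrix coefficients of highest and of lowest weight vectors \cite{LusZ}. Divide $\mathbf{O}^\pm_\Lambda$ by the ideal generated by the Frobenius images of the corresponding classical matrix coefficients with $\lambda\neq0$. The quotient is graded, with pieces which are finite over the local ring $\Lambda$. Modulo the maximal ideal $(\zeta-1)$ it is finite dimensional, because the Frobenius map of a finitely generated commutative $\mathbb{F}_p$-algebra is finite. By Nakayama's lemma, almost all the pieces vanish. Hence each of $\mathbf{O}^\pm_\Lambda$ lies in a finite $\Fr\Lambda[G]$-module, and so does their product.
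\end{proof}

By the \emph{classical limit} of a left ideal $\mc{I}\subseteq\cL_K$ we mean the image of $\mc{I}\cap\cL_R$ in $\QQ[G^{2g}]$.

\begin{Lemma}\label{lem:Visible}
Let $\mc{I}\subsetneq\mc{J}$ be left ideals of $\cL_K$ which contain $\mu(\cE^+)$, and which are stable under $U$ and under right multiplication by $\cL_K^U$. Then their classical limits are distinct.
\end{Lemma}
\begin{proof}
Let $N=(\mc{J}\cap\cL)/(\mc{I}\cap\cL)$, where $\cL$ is the form over $S$. The quotients of $\cL$ by both intersections are torsion free over $S$. Hence $N/sN$ is a subquotient of $\cL/s\cL$ for every nonzero $s\in S$, and we must show that $(N/\hbar N)\otimes\QQ\neq0$.

Choose finitely many points $x_j\in Z(\bar\QQ)$ with closed orbits, one over each leaf. Let $p$ be a large prime, so that their coordinates are integral over $\ZZ_{(p)}$. Let $N_\zeta$ be the specialization of $N$ at $v=\zeta\in\CC$. By Lemmas~\ref{lem:GenFree} and \ref{lem:Finite}, it is a nonzero finite module over $\CC[G^{2g}]$. Let $\mf{a}$ be its annihilator. By (F3), $\mf{a}$ is $G$-stable and contains the ideal of $Z$.

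We claim that $\mf{a}^G$ is a Poisson ideal of $\CC[G^{2g}]^G$; the argument is the usual one for Poisson orders \cite{BG}. By (F4), for $f\in\QQ[G^{2g}]^G$ there is a $U$-invariant lift $\tilde f$ of $\Fr f$ to $\cL\otimes\QQ$. The derivation $\Phi_p(v)^{-1}[\tilde f,\cdot\,]$ preserves $\cL\otimes\QQ$, $\mc{I}$ and $\mc{J}$. It thus induces an operator on $N_\zeta$, which satisfies the Leibniz rule with respect to a nonzero multiple of $\{f,\cdot\}$. Therefore $\{f,\mf{a}\}\subseteq\mf{a}$.

By Lemma~\ref{lem:Leaves}, the image in $\cM$ of the support of $N_\zeta$ contains a leaf. The support is closed and $G$-stable, so it contains one of the points $x_j$.

Let $\Lambda'$ be a discrete valuation ring in a number field, which dominates $\Lambda$ and contains the coordinates of $x_j$. By Lemma~\ref{lem:Finite}, the fibre of $N_\Lambda$ at $x_j\in G^{2g}(\Lambda')$ is a finite $\Lambda'$-module, and we have just seen that it is nonzero. By Nakayama's lemma it remains nonzero modulo $\zeta-1$. Since $\Lambda/(\zeta-1)=\mathbb{F}_p$, this shows that
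$$N/(p,\hbar)N\neq0\quad\text{for all large }p.$$
On the other hand, $N/\hbar N$ is a finitely generated $\ZZ[G^{2g}]$-module. If it were a torsion group, it would be killed by a single positive integer, contradicting the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Generic}]
For an ideal $I\subseteq A_K$, let $\mc{I}(I)\subseteq\cL_K$ be the preimage of the submodule $\cL_KI\subseteq P_K$. It is a left ideal of the kind considered in Lemma~\ref{lem:Visible}. The projection onto invariants is right $\cL_K^U$-linear, so $(\cL_KI)^U=I$. Hence distinct ideals $I$ give distinct left ideals $\mc{I}(I)$.

First let $I=\bigcap_n\hbar^nA$. This is a $K$-vector space, and so it is an ideal of $A_K$. Then $\cL_KI=\cL_RI$ lies in $P$ and is divisible by $\hbar$, so $\mc{I}(0)$ and $\mc{I}(I)$ have the same classical limit. By Lemma~\ref{lem:Visible}, $I=0$. Thus $A$ embeds in $\hat A$.

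Next let $I$ be a proper ideal of $A_K$. Applying Lemma~\ref{lem:Visible} to $\mc{I}(I)\subsetneq\cL_K$ shows that $(I\cap A)+\hbar A\neq A$. The $\hbar$-adic completion of $\big(A/(I\cap A)\big)\otimes_\QQ\CC$ is therefore a nonzero torsion free quotient of $\hat A$. By Theorem~\ref{thm:Formal}, $I\cap A$ maps to zero in $\hat A$. So $I=0$, and $A_K$ is simple.

Now let $z\in A$ be central. Modulo $\hbar$ it is a Casimir function on $\cM$, and hence a constant, since the open leaf is symplectic. Subtracting this constant, dividing by $\hbar$ and repeating, we see that $z\in\Ch\subset\hat A$. An embedding $\Sigma\times[0,1]\subset S^3$ and the Reshetikhin--Turaev invariant of ribbon graphs define an $R$-linear functional $\tau:A\to R$ with $\tau(1)=1$. Extending $\tau$ to $\hat A$, we get $z=\tau(z)\in R$. Thus $A_K$ is simple with centre $K$, and consequently $A_\Bbbk$ is simple with centre $\Bbbk$ for every $\Bbbk\supseteq K$.

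Finally, let $\mathbb{P}$ be the field of complex Puiseux series in $\hbar$. Each $\hat A[\hbar^{1/n}]$ is a separated torsion free deformation of the domain $\CC[\cM]$, so $\hat A\otimes_{\Ch}\mathbb{P}$ is a domain. The simple algebra $A_{\bar K}$ embeds in it. By the Nullstellensatz, a pair of zero divisors in $A_\Bbbk$ would specialize to a pair in $A_{\bar K}$. So $A_\Bbbk$ is a domain.
\end{proof}

\section{Applications}

\subsection{Skein Modules}
Suppose that $M$ is a compact oriented 3-manifold, and that $\Sigma$ is a component of its boundary. The skein module $\on{Sk}(M)$ over $K$ is then an $A_K$-module. The algebra $A_K$ is simple and infinite dimensional, which gives the following.

\begin{Theorem}
If $\on{Sk}(M)\neq0$, then it is infinite dimensional, and $A_K$ acts on it faithfully.
\end{Theorem}

\begin{Example}
If $M$ embeds in $S^3$, then the Reshetikhin--Turaev invariant shows that the empty skein is nonzero. So the action is faithful for every such $M$ and every $G$. For a handlebody and $G=SL_2$, this is the generic case of \cite{Le}.
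\end{Example}

\subsection{Specializations}
Let $A_S$ be the image of $\cL^U$ in $A_K$, and let $A^z$ be its specialization at $v=z\in\CC^\times$. At roots of unity the algebras $A^z$ have many finite dimensional representations. The next result says that all of them are asymptotically faithful, uniformly in the representation.

\begin{Theorem}
Let $a\in A_S$ be nonzero. For all but finitely many $z$, the element $a$ acts nontrivially on every nonzero $A^z$-module. Moreover, for each $d$ there are only finitely many $z$ such that $A^z$ has a nonzero module of dimension at most $d$.
\end{Theorem}
\begin{proof}
By Theorem~\ref{thm:Generic}, the ideal of $A_S$ generated by $a$ contains a nonzero $c\in S$. The first claim holds whenever $c(z)\neq0$.

Since $A_K$ is simple and infinite dimensional over its centre, it satisfies no polynomial identity, by Kaplansky's theorem. Take $a$ to be a nonzero value on $A_S$ of the standard polynomial of degree $2d$. By the Amitsur--Levitzki theorem, $a$ acts by zero on every module of dimension at most $d$, so the second claim follows from the first.
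\end{proof}

\subsection{Rings of Invariants}
We end with some cases of the Levasseur--Stafford conjecture which are settled by Theorem~\ref{thm:Diff}.

\begin{Example}[Matrix Invariants]
If $H$ is semisimple and $n\geq2$, then $\h^n$ dominates $\h$, and so does any representation containing it. Taking $H=PGL_k$, we see that the ring of differential operators on the invariants of $n$ matrices of size $k\times k$, under simultaneous conjugation, is simple.
\end{Example}

\begin{Example}[Simple Groups]
Suppose that $H$ is connected and $\h$ is simple. The inverse of the Cartan matrix has positive entries. So there is a constant $c>0$ such that $\langle\nu,\lambda\rangle\geq c\,\|\nu\|\,\rho_\h(\lambda)$ for all dominant weights $\nu$ and dominant cocharacters $\lambda$. If the irreducible summands of $V$ have highest weights $\nu_i$, it follows that $\rho_V\geq c\sum_i\|\nu_i\|\,\rho_\h$. Hence $\cD(V\git H)$ is simple for all but finitely many isomorphism classes of representations with $V^H=0$.

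For $H=SL_2$, the nonzero representations with $V^H=0$ which fail to dominate $\h$ are $\CC^2$, $\CC^2\oplus\CC^2$ and $\mf{sl}_2$. Their quotients are affine spaces, so the conjecture holds for every representation of $SL_2$.
\end{Example}

\end{document}
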